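\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\wti}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
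\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfx}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Universal covers of subvarieties of Siegel moduli spaces]{Universal covers of subvarieties\\ of Siegel moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a Hodge generic, locally irreducible subvariety of a Siegel moduli space $\calA_g(\Gamma)$. We show that its preimage in $\HH_g$ is irreducible if $Z$ has codimension at most $g(g-1)/4$, a bound which is asymptotically optimal. If the codimension is less than about $g^2/128$, we show that the preimage is also simply connected. It is then the universal cover of $Z$, and $\pi_1(Z)\cong\Gamma$. Nothing is assumed on the equations of $Z$.
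\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $\HH_g$ be the Siegel upper half-space, let $\Gamma$ be a subgroup of finite index of $\Sp_{2g}(\ZZ)$, and put $\calA_g(\Gamma)=\Gamma\backslash\HH_g$. A subvariety $Z\subset\calA_g(\Gamma)$ pulls back to an analytic subset $\wti Z\subset\HH_g$. One would like to know when $\wti Z$ is connected, when it is irreducible, and when it is the universal cover of $Z$. We borrow the following terms from Mondello and Salvati Manni \cite{MS}.

\begin{dfx}[Universal and absolute irreducibility]
We call $Z$ \emph{universally irreducible} if $\wti Z$ is irreducible, and \emph{absolutely irreducible} if $\Gamma'\backslash\wti Z$ is irreducible for all $\Gamma'\subset\Gamma$ of finite index.
\end{dfx}

For $g\geq3$, it is shown in \cite[Theorem A]{MS} that a divisor has connected preimage, and hence is universally irreducible if it is locally irreducible. By \cite[Theorems B and B']{MS}, the preimage of a complete intersection of codimension at most $g-2$ has finitely many irreducible components, so that the two notions above agree for it. The authors ask whether the bound $g-2$ is needed. Their hyperplane section theorem also shows that $\wti Z$ is simply connected for divisors when $g\geq4$, and for complete intersections in the Satake compactification whose boundary has codimension at least $3$.

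In projective space such results do not depend on equations. By Barth--Larsen and Fulton--Hansen, an irreducible subvariety of $\PP^n$ of dimension greater than $n/2$ is simply connected \cite{BL,FH,FL}, and there are analogues in Abelian varieties \cite{De}. The proofs move the subvariety by a transitive group of automorphisms. There is no such group for $\calA_g(\Gamma)$, and the analogous statement is false: a locus of products of codimension $g-1$ is a counterexample. The purpose of this paper is to show that, up to a codimension proportional to $\dim\calA_g(\Gamma)$, every locally irreducible counterexample lies in a special subvariety.

\subsection{Setting and conventions}

Let $V=\QQ^{2g}$ with its symplectic form $\omega$, let $G=\Sp(V)$, and put $n_g=g(g+1)/2$. The \emph{rank} of a symplectic space is half its dimension. Subvarieties are closed and algebraic. Smoothness, local (analytic) irreducibility and fundamental groups are meant in the orbifold sense.

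The set $\wti Z$ does not change when $\Gamma$ is replaced by a subgroup of finite index and $Z$ by its preimage. Hence in all proofs $\Gamma$ is neat, and we write $X=\calA_g(\Gamma)$. For the same reason our results apply to all arithmetic subgroups of $G$.

A point or an irreducible subvariety is \emph{Hodge generic} if it lies in none of the countably many proper special subvarieties. Let $Z$ be irreducible of positive dimension. Its \emph{monodromy group} $\Delta_Z$ is the image of $\pi_1(Z_\sm)\to\Gamma$, and the irreducible components of $\wti Z$ correspond to $\Gamma/\Delta_Z$. By \cite{An}, $Z$ is Hodge generic if and only if $\Delta_Z$ is Zariski dense in $G$. This holds if $Z$ is absolutely irreducible \cite[Section 8]{MS}.

\subsection{Main results}

Our main result is a Barth--Larsen theorem for $\calA_g(\Gamma)$.

\begin{mthm}\label{mthm:cover}
Let $g\geq3$ and $k=\lfloor (g-1)/8\rfloor$. Let $Z\subset\calA_g(\Gamma)$ be an irreducible, locally irreducible, Hodge generic subvariety of codimension less than $k^2/2$. Then $\wti Z$ is irreducible and simply connected. In particular, $\pi_1(Z)\to\Gamma$ is an isomorphism.
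\end{mthm}

The theorem applies to normal subvarieties, and its conclusion forces $Z$ to be Hodge generic. Irreducibility alone holds in a larger range.

\begin{mthm}\label{mthm:irr}
Let $g\geq3$ and let $Z\subset\calA_g(\Gamma)$ be a subvariety whose components are Hodge generic, of codimension at most $g(g-1)/4$. Then $\wti Z$ has finitely many irreducible components, and any two of them meet. In particular $\wti Z$ is connected, and the following hold.
\begin{itemize}
\item[(i)] If $Z$ is locally irreducible, it is universally irreducible.
\item[(ii)] If $Z$ is absolutely irreducible, it is universally irreducible.
\end{itemize}
\end{mthm}

Connectedness and claim (i) fail as soon as the codimension exceeds $g(g+1)/4$ (Example \ref{ex:half}), so the bound is asymptotically optimal. In the range considered in \cite{MS}, genericity is automatic.

\begin{mcor}\label{mcor:small}
For $g\geq3$, the conclusions of Theorem \ref{mthm:irr} hold for every subvariety $Z$ whose components have codimension at most $g-2$. If moreover $g\geq137$ and $Z$ is locally irreducible, then $\pi_1(Z)\cong\Gamma$.
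\end{mcor}

Here $g-2$ cannot be increased (Example \ref{ex:product}). The range of Theorem \ref{mthm:cover} has the correct order of magnitude, but we do not expect its constant to be optimal, and we have not been able to prove it in the whole range of Theorem \ref{mthm:irr}.

As in \cite{FH}, the proof of Theorem \ref{mthm:cover} studies $Z\times Z$ near the diagonal. We replace the missing automorphisms by families of \emph{compact} Shimura subvarieties of $X\times X$ which degenerate into the diagonal. This shows that loops in certain slices $\wti Z\cap(\{a\}\times\HH_j)$ are contractible in $\wti Z$. We then raise $j$ one unit at a time, by gluing along a simply connected complex of symplectic planes. The gluing needs the slices to be connected, which comes from the proof of Theorem \ref{mthm:irr}.

Several ingredients have precedents. Ax--Schanuel is used in \cite{GMST} to make Hodge generic subvarieties meet such slices, and positivity of averaged cycles is exploited in \cite{TT}. The behaviour of the $\lambda$-classes at the boundary comes from \cite{vdG,CMOP}, and the arithmeticity criterion from \cite{SV,MS}. At level one, our formula \eqref{eq:product} amounts to the multiplicativity of the tautological projection of \cite{CMOP}, a property studied in \cite{IL,CDF}. We need it at all levels and we include a proof.

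\subsection{Structure of the paper}

In Section \ref{sec:transv} we deduce transversality statements from Ax--Schanuel.

In Section \ref{sec:finite} we give a criterion for $\wti Z$ to have finitely many components.

In Section \ref{sec:bezout} we show that large Hodge generic subvarieties meet, and we prove Theorem \ref{mthm:irr}.

In Section \ref{sec:slices} we study slices of $\wti Z$ and the loops they contain.

In Section \ref{sec:gluing} we glue the slices, and we prove Theorem \ref{mthm:cover} and Corollary \ref{mcor:small}.

In Section \ref{sec:examples} we discuss the sharpness of the bounds.

\section{Leaves and transversality}\label{sec:transv}

This section shows that, away from finitely many special subvarieties, a Hodge generic subvariety is in general position with respect to all translates of a given algebraic subset of $\HH_g$.

\subsection{Leaves}

A point $z\in\HH_g$ is a complex structure $J_z$ on $V_\RR$, or equivalently a Lagrangian subspace $F_z\subset V_\CC$. Thus $\HH_g$ is open in the Lagrangian Grassmannian $\LG$. The spaces $F_z$ form the Hodge bundle $\EE$. We write $\HH(E)$ for the Siegel space of a symplectic space $E$.

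\begin{dfx}[Leaves]
Let $E\subset V_\RR$ be a symplectic subspace and $a\in\HH(E)$. We call $L(E,a)=\{a\}\times\HH(E^\perp)\subset\HH_g$ a \emph{leaf}. Its \emph{genus} is the rank of $E^\perp$. It is \emph{rational} if $E$ is defined over $\QQ$; no condition is put on $a$.
\end{dfx}

The leaves of genus $j$ are the non-empty intersections of $\HH_g$ with the Schubert varieties $\{F\supset I\}$, where $I\subset V_\CC$ is isotropic of dimension $g-j$. Those through $z$ correspond to the $j$-dimensional subspaces of $F_z^\vee$. Covectors at $z$ are quadratic forms on $F_z^\vee$, and a submanifold is transverse to a leaf at $z$ if and only if its conormal space restricts injectively to the corresponding subspace.

If $L=L(E,a)$ is rational, its quotient $X_L$ by $\Gamma\cap\Sp(E^\perp)$ is a Siegel moduli space which maps algebraically to $X$.

\subsection{Consequences of Ax--Schanuel}

Let $r\in\{1,2\}$ and let
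\[
\calP=\Gamma^r\backslash\bigl(\HH_g^r\times G(\CC)^r\bigr)
\]
be the bundle of symplectic frames of the de Rham bundles on $X^r$. It is algebraic, and so are its flat connection and the smooth map $\calP\to\LG^r$, $(z,h)\mapsto h^{-1}z$. The following is the Ax--Schanuel theorem with derivatives \cite[Theorem 1.3]{MPT}, in the form of \cite[Theorem 1.1]{BT}.

\begin{fact}\label{fact:AS}
Let $\Sigma\subset\calP$ be algebraic, let $h\in G(\CC)^r$, and let $N\subset\HH_g^r$ be an irreducible analytic germ of positive dimension such that $N\times\{h\}$ maps into $\Sigma$. If $\dim N>\dim\Sigma-\dim G^r$, then $N$ lies over a proper weakly special subvariety of $X^r$.
\end{fact}

Fix an irreducible subvariety $L_0\subset\LG^r$. If $r=2$, assume that both projections $L_0\to\LG$ are finite. The variety $\calP_0=\{(z,h)\in\calP: z\in hL_0\}$ has dimension $\dim G^r+\dim L_0$, and it is a bundle over $X^r$ with irreducible fibres. For $\Sigma\subset\calP_0$ put $\Sigma_h=\{z\in\HH_g^r:(z,h)\in\Sigma\}\subset hL_0$.

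\begin{prop}[Uniform general position]\label{prop:uniform}
Let $\kappa\leq\dim L_0$. Let $\Sigma\subset\calP_0$ be a subvariety, each component of which has codimension at least $\kappa$ or lies over a proper special subvariety. Then there is a finite union $\calS\subset X^r$ of proper special subvarieties such that
\[
\dim_z\Sigma_h\leq\dim L_0-\kappa\qquad\text{for all $h\in G(\CC)^r$ and all $z\notin\wti\calS$.}
\]
\end{prop}

\begin{proof}
The only proper weakly special subvarieties of positive dimension through a Hodge generic point are, for $r=2$, the fibres of the two projections. These contain no positive-dimensional germ of $hL_0$. So Fact \ref{fact:AS} gives the inequality whenever $z$ is Hodge generic.

We conclude by a standard definability argument (compare \cite{DR}). Over a suitable open fundamental set, the uniformization of $\calP$ is definable in $\RR_{\mathrm{an,exp}}$ \cite{PS,MPT,BT}. Hence so is the set of points $z$ of the fundamental set at which the inequality fails for some $h$. This set is a finite union of connected real-analytic cells \cite{DM}, each covered by countably many proper special subdomains. By Baire's theorem and analyticity, each cell lies in a single one.
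\end{proof}

\begin{cor}[Existence of transverse translates]\label{cor:transverse}
Let $Y\subset X^r$ be Hodge generic, of codimension at most $\dim L_0$. Then over the general point of $Y$ some translate of $L_0$ is smooth and transverse to $\wti Y$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:uniform} to $\Sigma=\calP_0|_Y$. Away from $\wti\calS$, the projection from $\{(z,h):z\in\wti Y\cap hL_0\}$ to $G(\CC)^r$ has fibres of the expected dimension. It is therefore a submersion at a general point, which is the required transversality. The condition is Zariski open in $\calP_0|_Y$.
\end{proof}

\subsection{Invariant forms}\label{ssc:forms}

Let $\calR$ be the ring of $G(\RR)$-invariant forms on $\HH_g$. Evaluation at a base point identifies $\calR$ with the forms on $\LG$ invariant under the compact form of $G$, and so with $H^*(\LG)$. The Chern forms $\lambda_i$ of $\EE$ correspond to the Chern classes of the universal quotient bundle. In particular $\lambda_1$ is a K\"ahler form and $\lambda_g^2=0$. Moreover $\lambda_g$ and $\lambda_g\lambda_{g-1}$ are the classes of the Schubert varieties that define the leaves of genus $g-1$ and $g-2$.

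Let $Y\subset X$ be an irreducible subvariety. It has finite volume, and the integrals over $Y$ of elements of $\calR$ are the Chern numbers of the canonical extension of $\EE$ to a smooth normal crossing compactification of a resolution of $Y$ \cite{Mu,CKS}.

The form $\sigma\in\calR$ attached to a Schubert variety is the average of its translates under the compact form of $G$, and these are all its translates. Hence
\begin{equation}\label{eq:positive}
\int_Y\sigma\lambda_1^e\geq0
\end{equation}
when the degree is the right one, and the inequality is strict if some translate is smooth and transverse to $\wti Y$ at some point. By Corollary \ref{cor:transverse}, it is strict whenever $Y$ is Hodge generic.

\section{Finitely many components}\label{sec:finite}

Here we use the class $\lambda_g\lambda_{g-1}$ to produce transvections in the monodromy group, so as to apply the following consequence of \cite[Theorem 1.2]{SV}.

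\begin{fact}[{\cite[Section 8]{MS}}]\label{fact:SV}
A Zariski dense subgroup of $\Sp_{2g}(\ZZ)$ has finite index if it contains non-trivial transvections along two linearly independent, $\omega$-orthogonal vectors.
\end{fact}

We also use that a connected algebraic subgroup of $G$ which is irreducible on $V_\CC$ and contains a transvection is equal to $G$ \cite[Proposition 6.4]{BH}.

\begin{prop}[Detecting large monodromy]\label{prop:detect}
Let $g\geq3$ and let $Z\subset X$ be irreducible of dimension $2g-1+e$, with $e\geq0$. The following are equivalent:
\begin{itemize}
\item[(a)] $Z$ is Hodge generic;
\item[(b)] $\wti Z$ is transverse to a leaf of genus $g-2$ at some smooth point;
\item[(c)] $\int_Z\lambda_g\lambda_{g-1}\lambda_1^e\neq0$;
\item[(d)] $\Delta_Z$ has finite index in $\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
Corollary \ref{cor:transverse} gives (a)$\Rightarrow$(b), inequality \eqref{eq:positive} gives (b)$\Rightarrow$(c), and (d)$\Rightarrow$(a) is clear. Assume (c).

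Let $Y\to Z$ be a resolution and $\ol Y$ a smooth projective compactification, with simple normal crossing boundary $\bigcup D_i$. The monodromy around $D_i$ is $1+N_i$, where $N_i\neq0$ because $Y\to X$ is proper. We have $N_iN_j=0$ if $D_i\cap D_j\neq\emptyset$. The universal family extends to a semiabelian scheme, whose torus rank at $y$ is the dimension of $\sum_{D_i\ni y}\im N_i$. Along $D_i$, the space $\im N_i$ spans a flat subbundle of $\EE^\vee$ with finite monodromy. Thus $\lambda_{g-1}|_{D_i}=0$ in the rational Chow ring if $N_i$ has rank at least $2$ (see \cite[Theorem 26]{CMOP}).

The top Chern class of the Hodge bundle of a principally polarized Abelian scheme is torsion \cite{vdG}. So the class $\lambda_g$ on $\ol Y$ is supported on $\bigcup D_i$, and (c) gives an index $i$ with $\lambda_{g-1}|_{D_i}\neq0$. Then $\im N_i=\QQ v$ is a line. If the torus rank were $1$ on all of $D_i$, then $\lambda_{g-1}|_{D_i}$ would be the top Chern class of the Hodge bundle of the Abelian part, and would vanish. Hence $D_i$ meets some $D_j$ with $\im N_j\not\subset\QQ v$.

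The Zariski closure $\mathbf M$ of $\Delta_Z$ is connected, semisimple, and normal in the generic Mumford--Tate group \cite{An}. The transvection $1+N_i$ acts non-trivially on exactly one irreducible summand of $V_\CC$, namely the span of $\Delta_Zv$. This summand has multiplicity one and is rational, so it is a subvariation of Hodge structure. If it were proper, $\EE$ would split as an orthogonal sum of two Hodge bundles. Each term of $\lambda_g\lambda_{g-1}$ would then contain the square of the top Chern form of one of them, contradicting (c). So $\mathbf M$ is irreducible, and $\mathbf M=G$.

We can therefore choose $w\in\Delta_Zv$ such that $N_iw$ and $N_jw$ are linearly independent. Take integers $(a,b)\neq(0,0)$ with $a\,\omega(w,N_iw)+b\,\omega(w,N_jw)=0$, and put
\[
w'=(1+N_i)^a(1+N_j)^bw=w+aN_iw+bN_jw.
\]
Then $\omega(w,w')=0$. As $w'\neq w$ is the image of $w$ under a unipotent map, $w$ and $w'$ are independent. Both lie in $\Delta_Zv$, so Fact \ref{fact:SV} gives (d).
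\end{proof}

\begin{cor}[Small codimension implies genericity]\label{cor:generic}
For $g\geq3$, an irreducible subvariety of $X$ of codimension at most $g-2$ is Hodge generic.
\end{cor}

\begin{proof}
A space $Q$ of quadratic forms on $\CC^j$ with $\dim Q<j$ restricts injectively to some hyperplane. Otherwise the pairs of linear forms $(\ell,\ell')$ with $\ell\ell'\in Q$ would form a subvariety of $\PP^{j-1}\times\PP^{j-1}$ of dimension at least $j-1$, mapping finitely to $\PP(Q)$. Applying this to a conormal space, with $j=g$ and then $j=g-1$, we obtain condition (b) of Proposition \ref{prop:detect}.
\end{proof}

\section{Intersections of Hodge generic subvarieties}\label{sec:bezout}

In this section we show that, after multiplication by $\lambda_g$, intersection numbers on $X$ can be computed in $\calR$. For related statements on compact quotients see \cite{Ve}.

\subsection{Two properties of $\lambda_g$}

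The first lemma patches connections in the manner of Goresky and Pardon \cite{GP}, keeping track of bounds.

\begin{lm}[A representative with compact support]\label{lm:compact}
On $X$ we have $\lambda_g=\lambda^c+d\psi$, where $\lambda^c$ is closed with compact support and $\psi$ is bounded. Consequently
\[
\int_X\eta\lambda_g=\int_X\eta\lambda^c,\qquad\int_Y\sigma\lambda_g=\int_Y\sigma\lambda^c
\]
for every closed integrable form $\eta$, every subvariety $Y$ and every $\sigma\in\calR$.
\end{lm}

\begin{proof}
Let $\nabla$ be the Chern connection of $\EE^\vee=V_\CC/F$. An isotropic subspace $I\subset V_\RR$ spans a trivial subbundle of $\EE^\vee$ over $\HH_g$. Let $\nabla^I$ be the sum of the trivial connection on this subbundle and of the projection of $\nabla$ to its orthogonal complement. Since $G(\RR)$ has finitely many orbits on the pairs $(z,I)$, the tensor $\nabla^I-\nabla$ and its covariant derivative are bounded uniformly in $I$.

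Let $\|v\|_z^2=\omega(v,J_zv)$ be the Hodge norm and let $I(z)$ be the span of the vectors $v\in\ZZ^{2g}$ with $\|v\|_z<1$. It is isotropic, because $|\omega(v,w)|\leq\|v\|_z\|w\|_z$. Choose a smooth invariant kernel $\rho(z,z')\geq0$ of integral $1$, supported where the two Hodge norms differ by a factor less than $2$. Then
\[
\nabla'_z=\int_{\HH_g}\rho(z,z')\,\nabla^{I(z')}_z\,dz'
\]
is a smooth $\Gamma$-invariant connection, and $\nabla'-\nabla$ and its covariant derivative are bounded. If $0\neq v\in\ZZ^{2g}$ has $\|v\|_z<1/2$, then $v$ defines a non-zero $\nabla'$-parallel section near $z$, so the form $\lambda^c=(-1)^gc_g(\nabla')$ vanishes near $z$. By Mahler's criterion $\lambda^c$ has compact support in $X$. We take for $\psi$ the Chern--Simons form.

The last claim follows from Stokes' theorem. Indeed $X$ is complete, so it has compactly supported cut-off functions tending to $1$ whose differentials tend uniformly to $0$.
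\end{proof}

An integrable form $\alpha$ on $X$ is a vector-valued function on $\Gamma\backslash G(\RR)$. Its mean value is an invariant form $\ol\alpha\in\calR$, and $\ol{\alpha\sigma}=\ol\alpha\sigma$ for $\sigma\in\calR$.

\begin{lm}[$\lambda_g$ only sees mean values]\label{lm:mixing}
If $\alpha,\beta$ are smooth closed $L^2$ forms on $X$ whose degrees add up to $2(n_g-g)$, then
$\int_X\alpha\beta\lambda_g=\int_X\ol\alpha\,\ol\beta\lambda_g$.
\end{lm}

\begin{proof}
Fix a leaf $L=L(E,a)$ of genus $g-1$ and a point $o\in L$. Let $H=\Sp(E^\perp)$, let $K_H$ be the stabilizer of $o$ in $H$, and put $W=\Gamma\backslash G(\RR)/K_H$. The invariant volume form of $G(\RR)/H$ induces a closed bounded form $\Theta$ on $W$. Since $s\in\Sp(E)$ commutes with $H$, it defines a map $p_s:W\to X$ by $p_s(x)=xs\cdot o$. Put
\[
I(s)=\int_Wp_s^*\alpha\wedge p_1^*\beta\wedge\Theta .
\]
A path from $1$ to $s$ gives a Lipschitz homotopy from $p_1$ to $p_s$ through measure-preserving maps. So $p_s^*\alpha-p_1^*\alpha$ is the differential of an $L^2$ form, and Stokes' theorem gives $I(s)=I(1)$, as above.

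On the other hand, $I(s)$ only involves the restrictions of the two forms to the $H$-orbits. As $s$ commutes with $H$, up to a constant
\[
I(s)=\sum\pm\int_{\Gamma\backslash G(\RR)}\alpha_\mu(xs)\,\beta_\nu(x)\,dx,
\]
where $\mu,\nu$ are complementary multi-indices for a basis of $T_oL$. By the Howe--Moore theorem \cite{HM}, as $s\to\infty$ this tends to the same expression for $\ol\alpha$ and $\ol\beta$. Hence $I(1)$ is unchanged when $\alpha,\beta$ are replaced by $\ol\alpha,\ol\beta$.

Finally, the fibre integral $(p_1)_*\Theta$ is the average of the conormal volume forms of the leaves of genus $g-1$. By Section \ref{ssc:forms} it is a non-zero multiple of $\lambda_g$.
\end{proof}

\subsection{From intersections to irreducibility}

\begin{prop}[B\'ezout property]\label{prop:bezout}
Let $g\geq3$ and let $Z_1,Z_2\subset X$ be Hodge generic subvarieties of codimensions $c_1,c_2$.
\begin{itemize}
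\item[(i)] If $c_1+c_2\leq n_{g-1}$, then $Z_1\cap Z_2\neq\emptyset$.
\item[(ii)] If $c_1+c_2\leq n_{g-2}$, then $Z_1\cap Z_2$ contains a Hodge generic subvariety of positive dimension.
\end{itemize}
\end{prop}

\begin{proof}
The class of $Z_i$ extends to a resolution of the Satake compactification. By the decomposition theorem \cite{BBD} it comes from the intersection cohomology of that compactification. By Zucker's conjecture, proven in \cite{Lo,SS}, it is then represented on $X$ by a smooth closed $L^2$ form $\alpha_i$.

Using Poincar\'e duality in $\calR$, define $\tau_i\in\calR$ by $\int_X\tau_i\sigma=\int_{Z_i}\sigma$ for all $\sigma\in\calR$. By Lemma \ref{lm:compact},
\[
\int_X\ol{\alpha_i}\,\sigma\lambda_g=\int_X\alpha_i\sigma\lambda^c=\int_{Z_i}\sigma\lambda^c=\int_X\tau_i\sigma\lambda_g ,
\]
and so $\ol{\alpha_i}\lambda_g=\tau_i\lambda_g$. Write $Z_1\cdot Z_2=\sum m_jY_j$, with each $Y_j\subset Z_1\cap Z_2$ irreducible of codimension $c_1+c_2$ in $X$. This cycle is represented by $\alpha_1\alpha_2$. Lemmas \ref{lm:compact} and \ref{lm:mixing} yield
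\begin{equation}\label{eq:product}
\sum_jm_j\int_{Y_j}\sigma\lambda_g=\int_X\alpha_1\alpha_2\sigma\lambda_g=\int_X\tau_1\tau_2\sigma\lambda_g
\qquad(\sigma\in\calR).
\end{equation}

The Schubert basis is self-dual, so all Schubert coefficients of $\tau_i$ are strictly positive by Section \ref{ssc:forms}. Hence $\tau_i-\varepsilon\lambda_1^{c_i}$ has non-negative coefficients for some $\varepsilon>0$. Products of Schubert classes have non-negative coefficients too. Take $\sigma=\lambda_1^e$ in case (i) and $\sigma=\lambda_{g-1}\lambda_1^e$ in case (ii), with the appropriate $e\geq0$. The right side of \eqref{eq:product} is at least $\varepsilon^2\int_X\lambda_1^{c_1+c_2}\sigma\lambda_g>0$. This proves (i), and (ii) follows from Proposition \ref{prop:detect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:irr}]
For $g\geq3$ we have $n_g-\lfloor g(g-1)/4\rfloor\geq2g-1$. By Proposition \ref{prop:detect}, $\wti Z$ has finitely many irreducible components $\wti Z_i$. Let $\Gamma'\subset\Gamma$ be a subgroup of finite index that preserves each of them. The subvarieties $\Gamma'\backslash\wti Z_i$ are Hodge generic, so they meet pairwise by Proposition \ref{prop:bezout}(i). Since $\wti Z_i$ is the full preimage of $\Gamma'\backslash\wti Z_i$, the $\wti Z_i$ meet pairwise as well. This implies (i). Claim (ii) holds because $\Gamma'\backslash\wti Z$ has as many components as $\wti Z$.
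\end{proof}

\section{Slices and their loops}\label{sec:slices}

In this section and the next, $Z$ and $k$ are as in Theorem \ref{mthm:cover} and $c$ is the codimension of $Z$. We may assume $c\geq1$, so that $k\geq2$. With $m=4k$ we have
\begin{equation}\label{eq:numerics}
g\geq2m+1,\qquad 2c<k^2,\qquad 2c\leq n_{m-2},\qquad c+2\leq n_{m-3}.
\end{equation}
By Theorem \ref{mthm:irr}, $\wti Z$ is irreducible.

\subsection{Connectedness of slices}

\begin{lm}[Slices are locally irreducible]\label{lm:unibranch}
There is a finite union $\calS\subset X$ of proper special subvarieties such that, for every leaf $L$ of genus $j\geq m$, the set $\wti Z\cap L$ is locally irreducible outside $\wti\calS$.
\end{lm}

\begin{proof}
We can fix $j$ and assume $j<g$. Let $L_0$ be the Schubert variety that defines the leaves of genus $j$. The normalization $f:Y\to Z$ is a homeomorphism. Let $\Sigma\subset\calP_0|_Z$ be the locus of pairs $(f(y),h)$ such that $Y$ is singular at $y$, or $f$ is not transverse to $hL_0$ at $y$.

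We claim that a divisor of $\calP_0|_Z$ contained in $\Sigma$ lies over a proper special subvariety. Through a general point of $\wti Z$ there passes a transverse leaf of genus $j-1$, by Corollary \ref{cor:transverse}. The leaves of genus $j$ that contain it are transverse too. They form a positive-dimensional projective space in the Grassmannian of leaves through that point, and such a space meets every divisor of the Grassmannian. So our divisor does not dominate $Z$, and it is the full preimage of a divisor $D\subset Z$. Now $Y$ is smooth at the general point of $f^{-1}(D)$, and there the image of $df$ contains the tangent space of $D$. By Corollary \ref{cor:transverse}, $D$ cannot be Hodge generic. The claim follows.

Let $\calS$ be given by Proposition \ref{prop:uniform} with $\kappa=c+2$, and put $e=n_j-c$. Near a point outside $\wti\calS$, the set $f^{-1}(L)$ is cut out by $\dim Y-e$ equations in a normal germ, and it is smooth off a subset of dimension at most $e-2$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, such a germ is not disconnected by removing an analytic subset of dimension at most $e-2$. Hence it is irreducible.
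\end{proof}

\begin{dfx}[Regular part of a slice]
Let $L$ be a leaf of genus $j\geq m-1$. We denote by $\Reg(L)$ the set of points of $(\wti Z_\sm\cap L)\setminus\wti\calS$ at which $\wti Z$ is transverse to some leaf of genus $j-2$ contained in $L$.
\end{dfx}

The condition $z\in\Reg(L)$ is open among pairs $(z,L)$ with $z\in\wti Z\cap L$. It implies that $L$ is transverse to $\wti Z$ at $z$. Thus $\Reg(L)$ is smooth, and it is the complement of an analytic subset of $\wti Z\cap L$. If $L'\subset L$, then $\Reg(L')\subset\Reg(L)$.

\begin{lm}[Rational slices are connected]\label{lm:connected}
Let $L$ be a rational leaf of genus at least $m$ with $\Reg(L)\neq\emptyset$. Then $\Reg(L)$ is connected, and the closure of its image in $X_L$ is Hodge generic.
\end{lm}

\begin{proof}
Let $N_1,N_2$ be irreducible components of $\wti Z\cap L$ that meet $\Reg(L)$. Their images in $X_L$ are subvarieties of codimension $c$ satisfying condition (b) of Proposition \ref{prop:detect}. So these images are Hodge generic and, after replacing $X_L$ by a finite cover, their full preimages are $N_1$ and $N_2$. By Proposition \ref{prop:bezout}(ii) and \eqref{eq:numerics}, they share a Hodge generic subvariety of positive dimension.

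Since $L\not\subset\wti\calS$, the preimage of $\calS$ in $X_L$ is a finite union of proper weakly special subvarieties. Hence $N_1$ and $N_2$ meet outside $\wti\calS$, and $N_1=N_2$ by Lemma \ref{lm:unibranch}.
\end{proof}

\subsection{Trivial leaves}

\begin{dfx}[Trivial leaves]
A leaf $L$ is \emph{trivial} if every loop in $\Reg(L)$ is contractible in $\wti Z$.
\end{dfx}

\begin{lm}[Triviality is a closed condition]\label{lm:closed}
A limit of trivial leaves of the same genus is trivial.
\end{lm}

\begin{proof}
By transversality and compactness, a loop in $\Reg(L)$ can be deformed inside $\wti Z$ to a loop in $\Reg(L')$, for every $L'$ sufficiently close to $L$.
\end{proof}

We will apply this to a dense family of rational leaves. The \emph{depth} of a non-zero rational symplectic subspace $U\subset V$ is the greatest common divisor of the values of $\omega$ on $U\cap\ZZ^{2g}$. It is $\Gamma$-invariant, and it can only increase on passing to a subspace.

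\begin{lm}[Deep subspaces are dense]\label{lm:deep}
Let $V'\subset V$ be a rational symplectic subspace of rank at least $2t$, and let $N>0$. The rational symplectic subspaces of $V'$ of rank $t$ and depth greater than $N$ are dense among the symplectic subspaces of $V'_\RR$ of rank $t$.
\end{lm}

\begin{proof}
Let $p>N$ be a prime and $\Lambda=V'\cap\ZZ^{2g}$. The space $\Lambda/p\Lambda$ has an isotropic subspace of dimension $2t$. Lift a basis of it to vectors of $\Lambda$ whose directions are close to those of a basis of the given real subspace. The depth of their span is divisible by $p$.
\end{proof}

We also need a variant of \cite[Lemma 1.5]{No}.

\begin{lm}[Spreading out a section]\label{lm:spread}
Let $T\to B'$ be a proper surjective morphism of irreducible varieties, with $B'$ smooth. Assume that, outside a subvariety of $B'$ of codimension at least $2$, each irreducible component of each fibre contains a smooth point of $T$ at which the map is a submersion. Let $\Omega$ be the universal cover of $B'$, and assume that $T_\Omega=T\times_{B'}\Omega$ is irreducible.

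If a covering space $\calI\to T_\Omega$ has a section over one fibre of $T_\Omega\to\Omega$, then it has a section over the smooth locus of $T_\Omega$.
\end{lm}

\begin{proof}
Take a resolution of $T$ which is an isomorphism over $T_\sm$, and let $\phi:T'\to\Omega$ be its base change. We pull $\calI$ back to the connected manifold $T'$. Over the complement $\Omega^\circ$ of a proper analytic subset, $\phi$ is a proper submersion and no component of a fibre is exceptional. The pairs consisting of a connected component $F$ of a fibre and of a section of $\calI$ over $F$ form a covering space $\calE\to\Omega^\circ$. It is not empty: the given section extends to a neighbourhood of its compact fibre, and so to all nearby fibres.

We show that $\calE$ is trivial. The group $\pi_1(\Omega^\circ)$ is normally generated by the boundaries of small discs $\DD$, transverse to a divisor of $\Omega\setminus\Omega^\circ$ at a general point $b$. Let $C$ be a connected component of $\phi^{-1}(\DD\setminus\{b\})$. By properness and semicontinuity of fibre dimension, the image of $\ol C$ in $T_\Omega$ contains an irreducible component of the fibre over $b$. So it contains a point of submersion. After shrinking $\DD$, we obtain a section of $\phi$ over $\DD$ with values in $\ol C$. It follows that the fibres of $C$ over $\DD\setminus\{b\}$ are connected. A section of $\calI$ over such a fibre is determined by its value on the lifted disc, over which $\calI$ is trivial. Hence $\partial\DD$ acts trivially on $\calE$.

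A sheet of $\calE$ now defines a section of $\calI$ over a non-empty open and closed subset of $\phi^{-1}(\Omega^\circ)$, which is connected. It extends to $T'$ because $\pi_1(\phi^{-1}(\Omega^\circ))\to\pi_1(T')$ is surjective.
\end{proof}

\subsection{Degenerating compact Shimura subvarieties into the diagonal}

\begin{prop}[The first trivial leaves]\label{prop:base}
Every leaf of genus $g-m$ is trivial.
\end{prop}

\begin{proof}
Let $\mathbb K$ be a quartic CM field, and take a Hermitian form on $\mathbb K^{2k}$ of signatures $(k,k)$ and $(2k,0)$. It is anisotropic, and $\mathbb K^{2k}$ has dimension $2m$ over $\QQ$. So its unitary group defines a compact Shimura subvariety of $\calA_m$, of dimension $s=k^2$ (see \cite{GMST}). For a rational symplectic $U\subset V$ of rank $m$, call \emph{models} the subdomains $D\subset\HH(U)$ obtained from its domain by rational symplectic isomorphisms $\mathbb K^{2k}\cong U$. Their union is dense in $\HH(U)$. By Lemmas \ref{lm:closed} and \ref{lm:deep}, it suffices to show that $L(U,a)$ is trivial when $U$ is deep enough and $a$ lies in a model $D$. We may assume that $\Reg(L(U,a))\neq\emptyset$ for some $a\in D$.

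Let $S$ and $B$ be the quotients of $D$ and of $\HH(U^\perp)$ by their stabilizers in $\Gamma\cap\Sp(U)$ and in $\Gamma\cap\Sp(U^\perp)$. Thus $S$ is compact. For $(y,y')\in\Omega=\HH(U^\perp)^2$ put
\[
D_{y,y'}=\bigl\{\bigl((a,y),(a,y')\bigr):a\in D\bigr\}\subset\HH_g\times\HH_g .
\]

\emph{Step 1: transversality.} For all $U$, $D$, $y$ and $y'$, the sets $D_{y,y'}$ are open in translates of one subvariety $L_0\subset\LG^2$ of dimension $s>2c$, whose two projections are injective. Let $\Sigma\subset\calP_0|_{Z\times Z}$ be the locus where $\wti Z\times\wti Z$ is singular or not transverse to $hL_0$. By Corollary \ref{cor:transverse}, it has codimension at least $2c+1$ in $\calP_0$. Proposition \ref{prop:uniform} gives a finite union $\calS_2\subset X\times X$ of proper special subvarieties, independent of $U$, $D$, $y$ and $y'$, with the following property:
\begin{itemize}
\item[$(*)$] if $D_{y,y'}$ misses $\wti\calS_2$, then every component of $(\wti Z\times\wti Z)\cap D_{y,y'}$ contains a transverse smooth point, and so has dimension $s-2c$.
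\end{itemize}

\emph{Step 2: avoiding $\calS_2$.} Since $S$ is compact, the pairs $(y,y')$ for which $D_{y,y'}$ meets $\wti\calS_2$ define a subvariety $\calB\subset B\times B$. We claim that $\calB$ has no Hodge generic point if $U$ is deep enough.

Suppose that $(y,y')$ is Hodge generic and that $x\in D_{y,y'}\cap\wti\calS_2$. The derived Mumford--Tate group of $x$ surjects onto $\Sp(U^\perp)^2$. As $\dim U<\dim U^\perp$, the corresponding simple factors act trivially on $U$, so this group contains $\Sp(U^\perp)^2$. The same is then true of the derived group of a component of $\wti\calS_2$ through $x$. That is a proper subgroup of $G\times G$, and it is not the graph of an automorphism. Hence one of its projections is a proper semisimple subgroup $\mathbf M\subset G$ containing $\Sp(U^\perp)$. Up to $\Gamma$-conjugacy, $\mathbf M$ belongs to a finite list that depends only on $\calS_2$.

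Exactly one irreducible $\mathbf M$-summand $V_{\mathbf M}$ of $V_\CC$ has dimension greater than $g$, and it contains $U^\perp$. It is therefore rational and symplectic. It is proper, because $\mathbf M\neq G$ contains transvections. Thus $0\neq V_{\mathbf M}^\perp\subset U$, and the depth of $U$ is bounded in terms of $\calS_2$. This proves the claim.

Fix $U$ deep enough. Each component of $\calB$ lies in a proper special subvariety of $B\times B$. Such a subvariety is a Hecke correspondence, or projects into a proper special subvariety of a factor. By Corollary \ref{cor:generic}, $\calB$ has codimension at least $2$.

\emph{Step 3: the family.} Let $T^\circ\subset S\times B\times B$ be the image of the set of triples $(a,y,y')$ such that $(a,y)$ and $(a,y')$ both lie in $\Reg(L(U,a))$. It is Zariski open in the preimage $T^+$ of $Z\times Z$ in $S\times B\times B$, and it is smooth of dimension $s+2\dim B-2c$. Its preimage in $S\times\Omega$ submerses onto a Zariski open subset of $S$, with fibres $\Reg(L(U,a))^2$. These are connected by Lemma \ref{lm:connected}. Hence the closure $T$ of $T^\circ$ is irreducible, and so is $T_\Omega\subset S\times\Omega$.

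By Lemma \ref{lm:connected} again, the image of $T$ in $B\times B$ contains Hodge generic points, so it is not contained in $\calB$. By $(*)$ and a dimension count, the proper map $T\to B\times B$ is surjective. Outside $\calB$, each component of a fibre of $T$ is then a component of the fibre of $T^+$, and so it contains a transverse smooth point. Near that point $T^+$ is smooth, equal to $T$, and submersive over $B\times B$. Thus Lemma \ref{lm:spread} applies to $T\to B\times B$.

\emph{Step 4: conclusion.} Let $\widehat Z$ be the universal cover of $Z$, and let $\Pi=\pi_1(\wti Z)$ act diagonally on $\widehat Z\times\widehat Z$. The quotient is a covering space of $\wti Z\times\wti Z$. It is equivariant for the diagonal action of $\Gamma=\pi_1(Z)/\Pi$, and it has an equivariant section over the diagonal. So it induces a covering space $\calI\to T_\Omega$ with a section over the fibre at any point $(y,y)$. By Lemma \ref{lm:spread}, $\calI$ has a section over $\Reg(L(U,a))^2$ for every $a\in D$. Fixing the first coordinate, we obtain a section of $\widehat Z\to\wti Z$ over $\Reg(L(U,a))$. Hence $L(U,a)$ is trivial.
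\end{proof}

\section{From the slices to the whole preimage}\label{sec:gluing}

The aim of this section is the following inductive step.

\begin{prop}[Raising the genus]\label{prop:step}
Let $g-m\leq j<g$. If all leaves of genus $j$ are trivial, then so are all leaves of genus $j+1$.
\end{prop}

By Lemma \ref{lm:closed} it is enough to treat a rational leaf $L=\{a\}\times\HH(V_L)$ of genus $j+1$ with $\Reg(L)\neq\emptyset$. We fix such a leaf. Note that $j\geq m+1\geq9$.

\subsection{A complex of symplectic planes}

Consider pairs $v=(P_v,x_v)$, where $P_v\subset V_{L,\RR}$ is a symplectic plane and $x_v\in\HH(P_v)$. Each defines a leaf $L_v\subset L$ of genus $j$. If $\sigma$ is a set of pairs with mutually orthogonal planes, then $L_\sigma=\bigcap_{v\in\sigma}L_v$ is a leaf of genus $j+1-|\sigma|$; we put $L_\emptyset=L$.

Let $\calK$ be the simplicial complex whose simplices are such sets $\sigma$, with at most three elements, with rational planes, and with $\Reg(L_\sigma)\neq\emptyset$. To construct simplices we use a consequence of Ratner's theory.

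\begin{fact}\label{fact:ratner}
Let $V'$ be a rational symplectic space of rank at least $3$ and let $\Gamma'\subset\Sp(V')$ be arithmetic. A non-empty, open, $\Gamma'$-invariant set of symplectic planes of $V'_\RR$ contains all rational symplectic planes outside finitely many $\Gamma'$-orbits.
\end{fact}

Indeed, these orbits correspond to closed orbits in $\Gamma'\backslash\Sp(V'_\RR)$ of the stabilizer of a plane. That is a maximal connected subgroup, semisimple without compact factors, so every sequence of distinct closed orbits equidistributes \cite{MoSh}, \cite[Theorem 1.3]{EMV}.

\begin{lm}[Adding a vertex]\label{lm:add}
Let $\sigma_1,\dots,\sigma_t$ be simplices of $\calK$ with at most two vertices, possibly empty. Let $V'\subset V_L$ be a rational symplectic subspace of rank at least $2$, orthogonal to all their planes. Among the pairs $v$ with $P_v\subset V'_\RR$, those for which every $\sigma_i\cup\{v\}$ is a simplex are dense.
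\end{lm}

\begin{proof}
Fix $\sigma=\sigma_i$. Consider the set of real symplectic planes $P\subset V_{L,\RR}$, orthogonal to the planes of $\sigma$, such that $\Reg(L_{\sigma\cup\{(P,x)\}})\neq\emptyset$ for some $x$. It is open, and invariant under the arithmetic group of $L_\sigma$. It is non-empty by Lemma \ref{lm:connected} and Corollary \ref{cor:transverse}, applied in $X_{L_\sigma}$ to leaves of genus $j-2-|\sigma|\geq m-3$. By Fact \ref{fact:ratner}, it contains every rational such plane $P$ of sufficiently large depth.

For such a $P$, the union over $x$ of the sets $\Reg(L_{\sigma\cup\{(P,x)\}})$ covers a non-empty algebraic variety, which submerses to the modular curve of $P$. So these sets are non-empty for all $x$ outside a discrete subset of $\HH(P)$. We conclude by Lemma \ref{lm:deep}.
\end{proof}

\begin{lm}[Topology of the complex]\label{lm:complex}
The complex $\calK$ is non-empty, connected and simply connected.
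\end{lm}

\begin{proof}
All vertices below are supplied by Lemma \ref{lm:add}. We use that the sum of a proper symplectic subspace and of a general plane is symplectic, and that $V_L$ has rank at least $6$.

Given two vertices $v_1,v_2$, choose a vertex $v_0$ such that both $P_{v_0}+P_{v_i}$ are symplectic. The orthogonal complement of $P_{v_0}+P_{v_i}$ contains a common neighbour of $v_0$ and $v_i$. So $\calK$ is connected.

Let $(v_i)$ be a closed edge path, indexed cyclically. Choose a vertex $v_*$ such that all the spaces $P_{v_*}+P_{v_i}$ and $P_{v_*}+P_{v_i}+P_{v_{i+1}}$ are symplectic. In the orthogonal complement of the latter, choose $w_i$ such that $\{v_i,v_{i+1},w_i\}$ and $\{v_*,w_i\}$ are simplices. It remains to contract each square $(v_*,w_{i-1},v_i,w_i)$. For this it suffices to join $w_{i-1}$ to $w_i$ by a path that lies in the links of both $v_*$ and $v_i$.

The complement $V'$ of $P_{v_*}+P_{v_i}$ in $V_L$ has rank at least $4$. Choose in it a common neighbour $u$ of $v_*$ and $v_i$, such that $P_u+P_w$ is symplectic for $w=w_{i-1}$ and $w=w_i$. For each such $w$, choose $u'$ in the complement of $P_u+P_w$ in $V'$ such that
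\[
\{u',w,v_*\},\quad\{u',w,v_i\},\quad\{u',u,v_*\},\quad\{u',u,v_i\}
\]
are simplices. The path $(w,u',u)$ lies in both links, as required.
\end{proof}

\subsection{Gluing the sections}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $\widehat Z\to\wti Z$ be the universal cover. For a vertex or an edge $\sigma$ of $\calK$, the set $\Reg(L_\sigma)$ is connected by Lemma \ref{lm:connected}, and $\widehat Z$ is trivial over it by hypothesis. So restriction of sections from a vertex to an edge is bijective. Since $\Reg(L_\sigma)\neq\emptyset$ for triangles, these sets of sections form a local system on $\calK$. By Lemma \ref{lm:complex} we can choose sections $s_v$ of $\widehat Z$ over $\Reg(L_v)$, one for each vertex, such that $s_v=s_w$ on $\Reg(L_{\{v,w\}})$ for every edge $\{v,w\}$. We show that they fit together continuously.

A point $z\in L$ and a $J_z$-stable plane $E\subset V_{L,\RR}$ determine the pair $v(z,E)=(E,J_z|_E)$, whose leaf passes through $z$. Let $\calO$ be the set of $(z,E)$, with $z\in\Reg(L)$, such that $L_{v(z,E)}$ contains a leaf of genus $j-3$ transverse to $\wti Z$ at $z$.

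Let $(z,E_1)\in\calO$. Then there are $J_z$-stable planes $E_2,E_3$ such that $E_1,E_2,E_3$ are mutually orthogonal, and the three leaves $L_{v(z,E_i)}$ contain one and the same transverse leaf of genus $j-3$. Trivialize $\widehat Z$ near $z$. By transversality, for $v_i$ close to $v(z,E_i)$, the intersection of $L_{v_i}$ with $\wti Z$ near $z$ is a small ball contained in $\Reg(L_{v_i})$, which varies continuously with $v_i$. If $v_i$ is a vertex, then $s_{v_i}$ selects a sheet of $\widehat Z$ over this ball.

Take any vertices $v_1,v_2$ close enough to $v(z,E_1),v(z,E_2)$. The complement of $P_{v_1}+P_{v_2}$ is close to that of $E_1+E_2$. By Lemma \ref{lm:add}, it contains a vertex $v_3$, close to $v(z,E_3)$, adjacent to both. For $i=1,2$, transversality shows that $\Reg(L_{\{v_i,v_3\}})$ has points in the balls of both $v_i$ and $v_3$. So $s_{v_1}$, $s_{v_3}$ and $s_{v_2}$ select the same sheet. Keeping $v_2$ fixed, we see that all vertices close enough to $v(z,E_1)$ select the same sheet.

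Since vertices are dense among all pairs, this defines a continuous lift $\calO\to\widehat Z$ of the projection $\calO\to\wti Z$. The fibres of this projection are Zariski open in projective spaces, hence connected. So the lift descends to a continuous section over the image of $\calO$. This image is the complement of an analytic subset of the connected manifold $\Reg(L)$, and it is non-empty by Lemma \ref{lm:connected} and Corollary \ref{cor:transverse}. Its fundamental group therefore surjects onto that of $\Reg(L)$, and $L$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:cover}]
By Theorem \ref{mthm:irr}, $\wti Z$ is irreducible. By Propositions \ref{prop:base} and \ref{prop:step}, the leaf $\HH_g$ is trivial. Now $\Reg(\HH_g)$ is non-empty by Proposition \ref{prop:detect}, so it is the complement of a proper analytic subset of $\wti Z$. As $\wti Z$ is locally irreducible, $\pi_1(\Reg(\HH_g))\to\pi_1(\wti Z)$ is surjective \cite[Section 2]{MS}. Hence $\wti Z$ is simply connected.
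\end{proof}

\begin{proof}[Proof of Corollary \ref{mcor:small}]
The components of $Z$ are Hodge generic by Corollary \ref{cor:generic}, and $g-2\leq g(g-1)/4$. So Theorem \ref{mthm:irr} applies. If $g\geq137$, then $k\geq17$ and $g-2\leq8k+6<k^2/2$, so Theorem \ref{mthm:cover} applies as well.
\end{proof}

\section{Examples}\label{sec:examples}

The following two examples delimit the possible ranges of our results.

\begin{example}[Loci of products]\label{ex:product}
Let $\Gamma$ be the principal congruence subgroup of level $3$, and let $Z$ be the image of $\HH_1\times\HH_{g-1}$. It has codimension $g-1$. It is smooth, being a component of the fixed locus of an involution. Its monodromy group has infinite index, so $\wti Z$ has infinitely many connected components. Thus the bound on the codimension in Corollary \ref{mcor:small} is sharp.
\end{example}

\begin{example}[Below half the dimension]\label{ex:half}
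Let $\Gamma$ be neat, let $\Gamma'\subsetneq\Gamma$ be a normal subgroup of finite index, and let $g(g+1)/4<c<n_g$. The intersection $Z'$ of $c$ very general hyperplane sections of $\calA_g(\Gamma')$ is smooth, irreducible and Hodge generic. For $1\neq\gamma\in\Gamma/\Gamma'$, containing both $x$ and $\gamma x$ imposes $2c>n_g$ conditions on the hyperplanes. Hence $Z'$ is disjoint from its translates. Its image in $\calA_g(\Gamma)$ is smooth and Hodge generic, and has disconnected preimage in $\HH_g$.
\end{example}

We end with two questions.
\begin{itemize}
\item[(1)] Does Theorem \ref{mthm:cover} hold in every codimension less than $g(g-1)/4$? Our constant comes from Proposition \ref{prop:base}, which needs a compact Shimura subvariety of dimension greater than $2c$ in genus less than $g/2$.
\item[(2)] Where, between $g(g-1)/4$ and $g(g+1)/4$, does the connectedness of $\wti Z$ first fail for Hodge generic subvarieties?
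\end{itemize}

\begin{thebibliography}{CMOP}

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BT]{BT} B.~Bakker, J.~Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem[BL]{BL} W.~Barth, M.~E.~Larsen, \emph{On the homotopy groups of complex projective algebraic manifolds}, Math. Scand. 30 (1972).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BH]{BH} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[CDF+]{CDF} S.~Canning, L.~Drakengren, J.~Feusi, D.~Holmes, A.~Iribar L\'opez, D.~Nesterov, D.~Oprea, R.~Pandharipande, J.~Schmitt, Z.~Sun, \emph{Torelli loci, product cycles, and the homomorphism conjecture for $\calA_g$}, arXiv:2601.04353.

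\bibitem[CMOP]{CMOP} S.~Canning, S.~Molcho, D.~Oprea, R.~Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, Algebraic Geometry 12 (2025); arXiv:2401.15768.

\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[DR]{DR} C.~Daw, J.~Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compositio Math. 154 (2018).

\bibitem[De]{De} O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. 467 (1995).

\bibitem[DM]{DM} L.~van den Dries, C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis, A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).

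\bibitem[FH]{FH} W.~Fulton, J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979).

\bibitem[FL]{FL} W.~Fulton, R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981.

\bibitem[vdG]{vdG} G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem[GP]{GP} M.~Goresky, W.~Pardon, \emph{Chern classes of automorphic vector bundles}, Invent. Math. 147 (2002).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[GMST]{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, J.~Tsimerman, \emph{Compact subvarieties of the moduli space of complex Abelian varieties}, arXiv:2404.06009.

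\bibitem[HM]{HM} R.~Howe, C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[IL]{IL} A.~Iribar L\'opez, \emph{Noether--Lefschetz cycles on the moduli space of abelian varieties}, arXiv:2411.09910.

\bibitem[Lo]{Lo} E.~Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).

\bibitem[MPT]{MPT} N.~Mok, J.~Pila, J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).

\bibitem[MS]{MS} G.~Mondello, R.~Salvati Manni, \emph{Universally irreducible subvarieties of Siegel moduli spaces}, arXiv:2105.03861.

\bibitem[MoSh]{MoSh} S.~Mozes, N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Mu]{Mu} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[No]{No} M.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

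\bibitem[PS]{PS} Y.~Peterzil, S.~Starchenko, \emph{Definability of restricted theta functions and families of abelian varieties}, Duke Math. J. 162 (2013).

\bibitem[SS]{SS} L.~Saper, M.~Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).

\bibitem[SV]{SV} S.~Singh, T.~N.~Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014).

\bibitem[TT]{TT} S.~Tayou, N.~Tholozan, \emph{Equidistribution of Hodge loci II}, Compositio Math. 159 (2023).

\bibitem[Ve]{Ve} T.~N.~Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. 125 (2001).

\end{thebibliography}

\end{document}
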